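\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\Action}{\mathcal{A}}
\newcommand{\Poi}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\What}{\widehat W}
\newcommand{\CO}{\mathcal{CO}}

\begin{document}
\begin{abstract}
We prove Arnol'd's chord conjecture for the contact boundary at infinity of every smooth complex affine variety, and for the link of every smoothable normal isolated singularity. The result holds for all contact forms and all closed Legendrians, with a bound on the length of the chord that does not depend on the Legendrian. It extends a theorem of Shelukhin on weighted homogeneous hypersurface singularities.

Following Mohnke and Lisi, we turn the absence of an orbit into a closed Lagrangian whose periods are multiples of a large number. In our setting this Lagrangian lies in a region that need not be displaceable. We exclude it by using circle actions that are only locally defined, together with a squaring operation in mod $2$ Floer cohomology.
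\end{abstract}
\title[Reeb chords, affine varieties and singularities]{Reeb chords on boundaries of affine varieties and links of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

This paper proves the existence of Reeb chords on the two basic families of contact manifolds that come from complex algebraic geometry: boundaries at infinity of smooth affine varieties, and links of smoothable isolated singularities.

Let $(Y,\xi)$ be a closed cooriented contact manifold and $\alpha$ a contact form for $\xi$. The \textit{Reeb vector field} $R$ is determined by $\alpha(R)=1$ and $i_R d\alpha=0$, and we write $\phi_t$ for its flow. A \textit{chord} of length $t>0$ of a Legendrian $\Lambda\subset Y$ is a trajectory from a point $x\in\Lambda$ to $\phi_t(x)\in\Lambda$. Arnol'd's \textit{chord conjecture} \cite{Arnold} is said to hold for $(Y,\xi)$ if every closed Legendrian has a chord for every contact form.

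Mohnke \cite{Mohnke} proved the conjecture for boundaries of subcritical Stein domains, and Zhou \cite{Zhou} extended this to Liouville domains with vanishing symplectic cohomology. Hutchings and Taubes \cite{HT} proved it in dimension three. Bro\'ci\'c, Cant and Shelukhin \cite{BCS} treated conormal Legendrians. The closest results to ours are recent. Guo and Zhou \cite{GZ} proved the conjecture for $ST^*T^3$ and some other five-manifolds. Bro\'ci\'c and Cant \cite{BC} proved it when the symplectic cohomology of a filling satisfies an algebraic condition, which they verify for cotangent bundles of products of spheres. Shelukhin \cite{Shelukhin} proved it, among other cases, for Liouville fillable manifolds that carry a positive loop of contactomorphisms. This covers the links of \textit{weighted homogeneous} isolated hypersurface singularities.

We will assume nothing about symplectic cohomology, and we will not need a globally defined loop. Our starting point is Mohnke's construction, and the use that Lisi \cite{Lisi} made of it for homoclinic orbits: if the desired orbit does not exist, then a fixed compact region contains closed Lagrangians whose periods are multiples of an arbitrarily large number. Both authors conclude by displacing the region and applying Chekanov's inequality \cite{Chekanov}. A neighbourhood of $Y$ cannot be displaced once the filling has non-zero symplectic cohomology \cite{Ritter}, so most of our work goes into finding a substitute for this last step.

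We need a few definitions to state the results.

We say $(Y,\xi)$ is \textit{Liouville fillable} if it bounds a compact exact symplectic manifold $(W,d\lambda)$ whose Liouville vector field points outward along $Y$, with $\xi=\ker\lambda|_Y$.

Let $X\subset\C^k$ be an affine variety of complex dimension at least $2$. If $X$ is smooth, its \textit{boundary at infinity} is its intersection with a large sphere. If $X$ has an isolated singularity at $0$, the \textit{link} of the singularity is the intersection of $X$ with a small sphere about $0$. In both cases the contact structure is the field of complex tangencies.

Our sign convention for Hamiltonian vector fields is $i_{X_H}\omega=-dH$, and $\phi^t_H$ denotes the flow. When $\omega=d\lambda$, the \textit{action} of a path $\gamma$ parametrized by $[0,1]$ is
\[
\Action_H(\gamma)=\int_0^1H_t(\gamma(t))\,dt-\int\gamma^*\lambda .
\]

The \textit{symplectization} of $Y$ is $SY=(0,\infty)\times Y$ with $\lambda=r\alpha$, where $r$ is the first coordinate. Up to a canonical identification, it does not depend on $\alpha$. We say that $(Y,\xi)$ is \textit{piecewise periodic} if there are smooth, Poisson commuting functions $h_1,\dots,h_m$ on $SY$, each constant for $r$ small and constant for $r$ large, such that with $h=\max_ih_i$:
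\begin{enumerate}
\item[(P1)] $h$ is negative at one end of $SY$ and positive at the other;
\item[(P2)] for each $i$, every point near the compact \textit{face} $\{h=h_i=0\}$ lies on a $1$-periodic orbit of $h_i$, and these orbits have a common action $d_i\neq0$.
\end{enumerate}
Thus $\{h=0\}$ is a hypersurface with corners that separates the two ends, and a neighbourhood of each face carries its own circle action.

Our main results are the following.

\begin{theorem}\label{T:Periodic}
Let $(Y,\xi)$ be piecewise periodic and Liouville fillable. Then for every contact form $\alpha$ there is a constant $\ell(\alpha)$ such that every closed Legendrian in $Y$ has a Reeb chord of length at most $\ell(\alpha)$.
\end{theorem}

\begin{theorem}\label{T:Algebraic}
Let $(Y,\xi)$ be either
\begin{enumerate}
\item[(a)] the boundary at infinity of a smooth affine variety, or
\item[(b)] the link of a normal isolated singularity, assumed to be Liouville fillable.
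\end{enumerate}
Then the conclusion of Theorem \ref{T:Periodic} holds. In particular, the chord conjecture holds for $(Y,\xi)$.
\end{theorem}

No condition is placed on the topology of the Legendrian, or on the Chern class or log Kodaira dimension of the variety. The constant $\ell(\alpha)$ that we obtain is far from sharp. We also do not treat links that have no Liouville filling, since we need a filling to define Floer cohomology mod $2$.

A contact manifold with a periodic Reeb flow is piecewise periodic with $m=1$. The simplest example with corners is the boundary of $T^*T^n=(\C^*)^n$. Here $\{h=0\}$ is the boundary of $T^n\times[-1,1]^n$, and near its faces the $h_i$ are the functions $\pm p_j-1$. In this example the circle actions extend over the whole manifold, but in general they do not. Part (a) applies, for instance, to the complement of an arbitrary hypersurface in $\C^n$ or $\C P^n$, and to any product of smooth affine curves.

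The Milnor fibre of a smoothing is a Stein filling of the link. Part (b) therefore gives the following.

\begin{corollary}\label{C:Smoothable}
The chord conjecture holds for the link of every smoothable normal isolated singularity. In particular, it holds for the link of every isolated hypersurface or complete intersection singularity.
\end{corollary}

We now describe the idea of the proof. A Legendrian with no short chord gives a closed Lagrangian $L\subset\{1\le r\le2\}$ on which the periods of $\lambda$ lie in $A\Z$, with $A$ large. To each compact set $C$ we attach a number $\tau(C)$, the torsion of the unit in the Floer cohomology of $L$ relative to $C$. It takes the place of the displacement energy. It vanishes if $C$ misses $L$, and it is of order $A$ if $C$ is a neighbourhood of $L$. We sweep the hypersurface $\{h=0\}$ across $L$ by the Liouville flow, in a fixed number of steps, and show that $\tau$ of the swept region stays bounded independently of $A$.

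At each step, the circle action on a face gives a Floer class of action $d_i$ which is invertible near that face. The Floer cohomology of $L$ has nothing in this action, so the class should die on $L$, and this should bound $\tau$ near the face. The difficulty is that the class is a cocycle only up to terms whose action is higher by some small $\delta$, while the errors from earlier steps are much larger than $\delta$. Over $\Z/2$, however, a corrected square of the class is a cocycle up to $2\delta$. Squaring repeatedly overcomes any given error.

The ingredients have the following origins. Relative Floer cohomology and its Mayer--Vietoris property are due to Varolgunes \cite{Varolgunes}, and the Lagrangian groups with their products to Tonkonog and Varolgunes \cite{TV}. The classes attached to the faces are local versions of Seidel's elements \cite{Seidel97}, and are close to the low energy classes of Ganatra and Pomerleano \cite{GP}. The corrected square is the cochain formula behind the transgression theorems of Serre and Kudo; see \cite{May}. The strategy of restricting closed string classes to Mohnke's Lagrangian, below its first period, is due to Zhou \cite{Zhou}.

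Theorem \ref{T:Periodic} is proved in Section \ref{S:Periodic}. In Section \ref{S:Algebraic} we deduce Theorem \ref{T:Algebraic} from it, using McLean's normal form near a normal crossings divisor.

\section{The piecewise periodic case}\label{S:Periodic}

\begin{proof}[Proof of Theorem \ref{T:Periodic}]
Suppose the closed Legendrian $\Lambda$ has no chord of length at most $\ell$. Then
\begin{align*}
\iota:\Lambda\times[0,\ell]\times[1,2]&\longrightarrow SY\\
(x,t,r)&\longmapsto(r,\phi_t(x))
\end{align*}
is an embedding, and $\iota^*\lambda=r\,dt$. Choose a smooth simple closed curve $\Gamma$ in $[0,\ell]\times[1,2]$ enclosing area $\ell/2$. Then $L=\iota(\Lambda\times\Gamma)$ is a closed Lagrangian, and the integral of $\lambda$ over any loop in $L$ is an integer multiple of $\ell/2$. By the next theorem, $\ell\le2A_0$. We may therefore take $\ell(\alpha)=2A_0+1$.
\end{proof}

\begin{theorem}\label{T:Lagrangian}
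Let $(Y,\xi)$ be piecewise periodic and Liouville fillable. Fix a contact form $\alpha$ and a number $r_1>1$. There is a constant $A_0$ with the following property. If $L\subset\{1\le r\le r_1\}\subset SY$ is a non-empty closed Lagrangian, and all periods of $\lambda|_L$ lie in $A\Z$ for some $A>0$, then $A\le A_0$.
\end{theorem}

Before giving the proof, we set up the Floer theory that it uses. All coefficients are $\Z/2$.

Let $\What$ be the completion of a Liouville filling. The Liouville flow identifies $SY$ with the complement of the skeleton of $\What$, and we put $r=0$ on the skeleton. We parametrize this flow as $\psi_u$, $u>0$, so that $\psi_u^*\lambda=u\lambda$ and $r\circ\psi_u=ur$. The functions $h_i$ extend by constants to $\What$.

A possibly time dependent Hamiltonian on $\What$ is \textit{admissible} if it equals $\sigma r+\text{const}$ outside a compact set, with slope $\sigma>0$. We write $H\prec H'$ if $H<H'$ everywhere and the slope of $H$ is strictly smaller. For non-degenerate admissible $H$, let $CF(H)$ be the Floer cochain complex generated by all $1$-periodic orbits. The differential, and the continuation maps of monotone homotopies, do not decrease the action.

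For $s\in\R$ and $a>0$, let $CF^a_s(H)$ be the subquotient complex spanned by the generators with action in $[s,s+a)$. We call $s$ the \textit{level} and $a$ the \textit{depth}. There are tautological chain maps
\[
CF^a_s\to CF^b_s\quad(b\le a),\qquad T^c:CF^a_s\to CF^a_{s-c}\quad(c\ge0),
\]
which send a generator to itself if it lies in the new window, and to zero otherwise. We call the first one \textit{reduction}. Note that $T^c=0$ for $c\ge a$.

Let $L$ be a closed Lagrangian with periods in $A\Z$, and write $\lambda|_L=dG$ with $G:L\to\R/A\Z$. The generators of the Lagrangian complex are pairs $(\gamma,\Action)$, where $\gamma$ is a time one chord of $H$ from $L$ to $L$, and the action $\Action$ is a real number with
\[
\Action\equiv\Action_H(\gamma)+G(\gamma(1))-G(\gamma(0))\pmod A.
\]
In every operation, the action of the output is the sum of the actions of the inputs and the topological energy of the solution counted. At depth $a$, only solutions of energy less than $a$ matter. A non-constant holomorphic disk on $L$ has area at least $A$. Hence for $a<A$ there is no bubbling, and the complexes $CF^a_s(L;H)$ and all operations on them are defined just as for an exact Lagrangian. This is the truncation of \cite{Chekanov,Oh}. In the Lagrangian theory we always assume that the depth is less than $A$.

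For an autonomous admissible function $f$ and a compact set $C$, define
\begin{gather*}
HF^a_s(f)=\varinjlim_{H\prec f}H\big(CF^a_s(H)\big),\qquad
HF^a_s(L;f)=\varinjlim_{H\prec f}H\big(CF^a_s(L;H)\big),\\
HF^a_s(L;C)=\varinjlim_{H|_C<0}H\big(CF^a_s(L;H)\big),
\end{gather*}
where $H$ runs over non-degenerate admissible Hamiltonians. There are restriction maps from $C$ to its compact subsets. If $f\le c$ on $C$, then subtracting $c$ from the Hamiltonians gives a map
\[
HF^a_s(L;f)\to HF^a_{s-c}(L;C),
\]
which we call \textit{restriction with bound $c$}. Raising the bound by $c'$ composes this map with $T^{c'}$.

For $c>0$, the usual unit of a Hamiltonian $H>-c$ has action at least $-c$. It gives classes $e_c$ of level $-c$ in $HF(L;C)$, and in $HF(f)$ and $HF(L;f)$ when $f\ge0$. These classes are preserved by reduction, by restriction to subsets and by restriction with bound $0$. Moreover $T^{c'}e_c=e_{c+c'}$.

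To define products, we fix a proper smooth map $\rho:\What\to\R^{m+1}$ with Poisson commuting components. We require that, outside a compact set, the first component is a positive multiple of $r$ and the others are constant. Let $\Poi$ be the algebra of smooth functions of $\rho$. A compact set is \textit{saturated} if it is a union of fibres of $\rho$. For saturated $C$, the admissible $f\in\Poi$ that are negative on $C$ are cofinal among all admissible Hamiltonians negative on $C$.

On a surface with two inputs and one output, let $\beta_1,\beta_2$ be closed $1$-forms that vanish along the boundary, if there is one. We require $\beta_j=dt$ on the $j$-th input and on the output, and $\beta_j=0$ on the other input. For $f,g\in\Poi$, the Hamiltonian $1$-form $f\beta_1+g\beta_2$ is flat, since $\{f,g\}=0$. To multiply classes of $f$ and $g$, we use this form for slightly smaller functions $f'\prec f$ and $g'\prec g$ in $\Poi$. On the ends we join it to non-degenerate Hamiltonians by strictly increasing homotopies, which leave room for generic perturbations. The geometric energy of a solution is then at most its topological energy, and the maximum principle holds at infinity.

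The resulting structure has the following standard properties. We refer to \cite{Ritter} for the operations in a Liouville manifold, and to \cite{TV,AGV} for their compatibility with the action.

\begin{enumerate}
\item[(F1)] For admissible $f,g\in\Poi$ there are associative products
\[
HF^a_s(f)\otimes HF^a_{s'}(g)\to HF^a_{s+s'}(f+g),
\]
and likewise for $HF(L;\cdot)$. They induce a product on $HF^a(L;C)$ for saturated $C$. The products commute with reduction, with $T^c$, and with restriction, where the bounds add. Multiplication by $e_c$ is $T^c$, followed by the natural map to the larger Hamiltonian. The product of periodic orbits is commutative.
\item[(F2)] There are closed--open maps $\CO:HF^a_s(f)\to HF^a_s(L;f)$. They commute with reduction, and preserve products and the classes $e_c$.
\item[(F3)] If a class of depth $a+b$ reduces to zero at depth $b$, then its reduction to depth $a$ is of the form $T^bw$.
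\item[(F4)] If $C\cap L=\emptyset$, then $HF^a_s(L;C)=0$. If $C$ is a neighbourhood of $L$, then $HF^a_s(L;C)=0$ whenever $[s,s+a]\cap A\Z=\emptyset$, and $e_c\ne0$ at depth $a$ for $c<a$.
\end{enumerate}

Property (F3) comes from the exact sequence
\[
0\to CF^a_{s+b}\to CF^{a+b}_s\to CF^b_s\to0.
\]
For the first part of (F4), pick $a'\in(a,A)$ and a cofinal sequence $H_j$ that is equal near $L$ to $ja'$ plus a small perturbation. Every continuation strip from $H_j$ to $H_{j+1}$ has non-negative topological energy close to $a'$ modulo $A$. Its energy thus exceeds $a$, and the continuation map vanishes. For the second part, use cofinal Hamiltonians that are $C^2$-small extensions of a Morse function near $L$. The actions then cluster at $A\Z$, and each cluster is a copy of the Morse complex of $L$ with its usual unit, as in \cite{Chekanov}.

\begin{proof}[Proof of Theorem \ref{T:Lagrangian}]
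The proof relies on Lemmas \ref{L:MV}, \ref{L:Local} and \ref{L:Square}, which are stated and proved afterwards.

We first make some choices that do not depend on $L$. For $u>0$, put $h_i^u=u\,h_i\circ\psi_u^{-1}$ and $h^u=\max_ih_i^u$. These functions again satisfy (P1) and (P2), with actions $ud_i$. After such a rescaling, we may assume that the $h_i$ are constant on $\{r\ge1/2\}$. Choose $\bar u>r_1$ so large that the $h_i^{\bar u}$ are constant on $\{r\le r_1+1\}$, and let $B=\{r\le\bar u\}$.

Let $\rho_0$ be a smooth non-decreasing function of $r$, equal to $0$ for $r\le1/2$ and to $r$ for $r\ge1$. Put $\rho=(\rho_0,h_1,\dots,h_m)$. At scale $u$, we use the products and saturated sets associated to $\rho\circ\psi_u^{-1}$. For $1\le u\le\bar u$, the set $B$ is saturated at scale $u$, and so are
\[
K_u=B\cap\{h^u\le0\},\qquad E_u=B\cap\{h^u\ge0\}.
\]

For small $\epsilon_0>0$, the set $C_i=\{h\le0,\ h_i\ge-\epsilon_0\}$ is a compact subset of $SY$, and lies in the neighbourhood of the $i$-th face given by (P2). It is empty if the face is empty, and we ignore such indices below. Lemma \ref{L:Local} provides functions $p_i$ and a depth $\delta>0$. We decrease $\delta$ so that it serves for all $i$, and so that $\delta\le\epsilon_0$ and $\delta\le|d_i|/2$. Define the saturated sets
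\[
Z_{i,u}=\{h^u\le0,\ h_i^u\ge-u\delta/4\}\subset K_u .
\]
Since $h$ is constant near both ends, there is $v>1$ such that $|h\circ\psi_{v'}-h|\le\delta/4$ for all $v'\in[1/v,v]$. Hence, for $u,u'\in[1,\bar u]$,
\begin{equation}\label{E:Sweep}
E_{u'}\subset E_u\cup Z_{1,u}\cup\dots\cup Z_{m,u}\qquad\text{if }1/v\le u'/u\le v.
\end{equation}

Now let $L$ be as in the statement, and put $a=A/3$. For a compact set $C$, define
\[
\tau(C)=\inf\{c>0\mid e_c=0\text{ in }HF^a_{-c}(L;C)\}.
\]
This number does not involve $\rho$, and it is monotone under inclusion. By (F4), $\tau(C)=0$ if $C$ misses $L$, and $\tau(C)=a$ if $C$ is a neighbourhood of $L$. If $C$ is saturated and $c>\tau(C)$, then by (F1), $T^c$ annihilates $HF^b(L;C)$ for every $b\le a$.

We record three facts about sets $C$, $C'$ that are saturated at a common scale. First,
\begin{equation}\label{E:Subadditive}
\tau(C\cup C')\le\tau(C)+\tau(C').
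\end{equation}
Indeed, take $c>\tau(C)$ and $c'>\tau(C')$, say with $c\ge c'$. The class $e_c$ of $C\cup C'$ restricts to zero on both sets. By Lemma \ref{L:MV}, it is the image of a class of $C\cap C'$ under the connecting map. That class is annihilated by $T^{c'}$, so $e_{c+c'}=0$.

Second, for classes $y,w$ of $C$ of any common depth,
\begin{equation}\label{E:Nakayama}
y=T^c(yw)\text{ with }c>0\quad\Longrightarrow\quad y=0,
\end{equation}
because iterating gives $y=T^{kc}(yw^k)$ for all $k$.

Third,
\begin{equation}\label{E:Depth}
e_c=0\text{ in }HF^b_{-c}(L;C)\text{ with }c<b\le a\quad\Longrightarrow\quad\tau(C)\le c.
\end{equation}
To see this, apply (F3) to $e_c$ at depth $a+b<A$. At depth $a$ we obtain $e_c=T^bw=T^{b-c}(e_cw)$, and \eqref{E:Nakayama} applies.

We come to the main estimate. Let $u\in[1,\bar u]$, and let $N\ge4$ be a power of $2$. We claim that
\begin{equation}\label{E:Main}
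\tau(E_u)<\frac{N\delta}{4}\ \text{ and }\ A>3\bar uN|d_i|\quad\Longrightarrow\quad\tau(Z_{i,u})\le uN\delta .
\end{equation}
Conjugation by $\psi_u$ multiplies Hamiltonians, actions and depths by $u$. Since $B\subset\psi_u(B)$, it transports the conclusions of Lemma \ref{L:Local} to scale $u$. While proving the claim, we therefore write $h_i,p,d,\delta$ for $h_i^u$, $u\,p_i\circ\psi_u^{-1}$, $ud_i$, $u\delta$, and we write $K,E,Z$ for $K_u,E_u,Z_{i,u}$. In this notation we have
\[
\tau(E)<N\delta/4,\qquad N\delta\le N|d|/2<a,
\]
and we must show $\tau(Z)\le N\delta$.

Put $\eta=\delta/4N$. By Lemma \ref{L:Local}, there are classes $x^\pm\in HF^\delta_{\pm d-\eta}(p\pm h_i)$ with $x^+x^-=e_{2\eta}$. Applying Lemma \ref{L:Square} repeatedly, we obtain classes
\[
x^\pm_N\in HF^{N\delta}_{\pm Nd-\delta/4}\big(N(p\pm h_i)\big)
\]
whose reductions to depth $\delta$ are $(x^\pm)^N$. The product $x_N^+x_N^-\in HF^{N\delta}_{-\delta/2}(2Np)$ therefore reduces to $(e_{2\eta})^N=e_{\delta/2}$ at depth $\delta$. Since $p=0$ on $Z$, we may restrict $\CO(x_N^+x_N^-)$ to $Z$ with bound $0$. This gives a class
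\begin{equation}\label{E:AlmostUnit}
z\in HF^{N\delta}_{-\delta/2}(L;Z)\quad\text{which reduces to $e_{\delta/2}$ at depth $\delta$}.
\end{equation}

On the other hand, $p+h_i\le0$ on $K$. Let $y^+$ be the restriction of $\CO(x_N^+)$ to $K$ with bound $0$. Since $\tau(K\cap E)\le\tau(E)<N\delta/4$, the class $T^{N\delta/4}y^+$ restricts to zero on $K\cap E$. Apply Lemma \ref{L:MV} to $B=K\cup E$ and the pair $(T^{N\delta/4}y^+,0)$. It shows that $T^{N\delta/4}y^+$ is the restriction of a class in
\[
HF^{N\delta}_s(L;B),\qquad s=Nd-(N+1)\delta/4 .
\]
Every point of $[s,s+N\delta]$ is within $N\delta\le N|d|/2$ of $Nd$. Since $d\neq0$ and $A>3N|d|$, this interval misses $A\Z$. The group vanishes by (F4), and so
\begin{equation}\label{E:Dies}
T^{N\delta/4}y^+=0 .
\end{equation}

On $Z$ we have $p-h_i\le\delta/4$. Let $y^-$ be the restriction of $\CO(x_N^-)$ to $Z$ with bound $N\delta/4$. By (F1) and (F2),
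\[
(y^+|_Z)\,y^-=T^{N\delta/4}z .
\]
Together with \eqref{E:Dies}, this gives $T^{N\delta/2}z=0$.

We now reduce to depth $(N-1)\delta$. By \eqref{E:AlmostUnit} and (F3), $z=e_{\delta/2}+T^\delta w$ for some $w$. Put $c=(N+1)\delta/2$ and apply $T^{N\delta/2}$ to obtain
\[
e_c=T^{c+\delta/2}w=T^{\delta/2}(e_cw).
\]
By \eqref{E:Nakayama}, $e_c=0$ at depth $(N-1)\delta$. Since $N\ge4$, we have $c<(N-1)\delta$. Hence \eqref{E:Depth} gives $\tau(Z)\le c\le N\delta$. This proves \eqref{E:Main}, and we return to the original notation.

It remains to sweep across $L$. By (P1), at one endpoint $u$ of $[1,\bar u]$ the function $h^u$ is negative near $\{1\le r\le r_1\}$, and at the other endpoint it is positive there. Choose $u_0,\dots,u_J$ in $[1,\bar u]$, running from the first of these endpoints to the second, with consecutive ratios in $[1/v,v]$. Then
\[
\tau(E_{u_0})=0,\qquad\tau(E_{u_J})=A/3 .
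\]
Put $\Delta_0=1$. Given $\Delta_j$, let $N_j\ge4$ be the least power of $2$ with $N_j\delta\ge4\Delta_j$, and put $\Delta_{j+1}=\Delta_j+m\bar uN_j\delta$. The constant
\[
A_0=\max\big\{3\Delta_J,\ 3\bar uN_J\max_i|d_i|\big\}
\]
does not depend on $L$. Suppose $A>A_0$. If $j<J$ and $\tau(E_{u_j})<\Delta_j$, then \eqref{E:Sweep}, \eqref{E:Subadditive} and \eqref{E:Main} give $\tau(E_{u_{j+1}})<\Delta_{j+1}$. By induction $A/3<\Delta_J$, which is a contradiction.
\end{proof}

The first of the three lemmas is a Lagrangian version of the theorem of Varolgunes \cite{Varolgunes}, and we follow his method.

\begin{lemma}\label{L:MV}
Let $C$ and $C'$ be saturated, and let $a<A$. The restriction maps fit into an exact triangle
\begin{multline*}
HF^a_s(L;C\cup C')\to HF^a_s(L;C)\oplus HF^a_s(L;C')\\
\to HF^a_s(L;C\cap C')\to HF^a_s(L;C\cup C'),
\end{multline*}
whose connecting map commutes with the maps $T^c$.
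\end{lemma}

\begin{proof}
We may assume both sets are non-empty. Let $\Omega\subset\R^{m+1}$ be the open set of points strictly closer to $\rho(C')$ than to $\rho(C)$, and let $\Omega'$ be the open set defined by the opposite inequality. These sets are disjoint. Moreover $\rho^{-1}(\Omega)$ contains $C'\setminus C$ and misses $C$, and symmetrically for $\Omega'$.

Choose a cofinal sequence $F_1\prec F_2\prec\cdots$ in $\Poi$ for $C\cup C'$. Choose a non-decreasing sequence of non-negative smooth functions, compactly supported in $\Omega$ and flat along their zero sets, that tends to infinity at every point of $\Omega$. Let $b_j\in\Poi$ be their pullbacks by $\rho$. Define $b'_j$ in the same way from $\Omega'$. By Dini's theorem, the four sequences
\[
F_j,\qquad F_j+b_j,\qquad F_j+b'_j,\qquad F_j+b_j+b'_j
\]
are cofinal for $C\cup C'$, $C$, $C'$ and $C\cap C'$ respectively.

To make them non-degenerate, replace each of the four functions $F$ at stage $j$ by $k_j+F\circ(\phi^t_{k_j})^{-1}$, which generates $\phi^t_{k_j}\phi^t_F$. Here $k_j$ is one generic compactly supported Hamiltonian, small enough that the sequences remain increasing and cofinal. The inequalities among the four functions are preserved. A chord has the form $\phi^t_{k_j}\phi^t_F(x)$, and $\phi_F^t$ preserves $\rho$. Thus $b_j\circ(\phi^t_{k_j})^{-1}$ and $b'_j\circ(\phi^t_{k_j})^{-1}$ are constant along each chord. We call these constants $b$ and $b'$. At most one of them is non-zero.

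At each stage, monotone interpolation gives a square of continuation maps, together with a homotopy between the two composites. The spaces of monotone homotopies are convex, so consecutive squares are joined by homotopy commutative cubes, and we may form their mapping telescope as in \cite{Varolgunes}. All of this commutes with $T^c$. The exact triangle follows once the total complex of each square is shown to be acyclic.

This total complex is finite dimensional. Filter it by action. The associated graded differential counts solutions of zero topological energy. For an edge that adds $b_j$, these are exactly the constant solutions at chords with $b=0$. They are regular, since the chords are non-degenerate and $b_j$ is flat along them. The same holds for $b_j'$. The homotopy contributes nothing, since its zero energy solutions are regular for every value of the parameter, and hence are not isolated. Transversality for the remaining solutions is achieved by perturbing the almost complex structure, and by perturbing the homotopies where they are strictly increasing. This does not affect the preceding description.

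The associated graded complex therefore splits as follows. A chord with $b=b'=0$ belongs to all four corners, and gives a square of identity maps. The chords with $b>0$ are matched in pairs by the two edges that add $b'_j$. The chords with $b'>0$ are matched in pairs by the two edges that add $b_j$. Each summand is acyclic.
\end{proof}

The second lemma produces the classes attached to a face. We keep the notation $\rho$, $B$, $\epsilon_0$, $C_i$ from the proof of Theorem \ref{T:Lagrangian}.

\begin{lemma}\label{L:Local}
For each $i$ there are a number $\delta>0$ and an admissible function $p=p_i\in\Poi$ with the following properties.
\begin{enumerate}
\item $p\ge0$ everywhere, $p=0$ on $C_i$, and $p+h_i\le0$ on $B\cap\{h\le0\}$.
\item For every $\eta\in(0,\delta/2)$ there are classes $x^\pm\in HF^\delta_{\pm d_i-\eta}(p\pm h_i)$ with
\[
x^+x^-=e_{2\eta}\in HF^\delta_{-2\eta}(2p).
\]
\end{enumerate}
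The same then holds for any smaller $\delta$.
\end{lemma}

\begin{proof}
There are three steps. We construct $p$, confine the low energy solutions to the domain of the circle action, and then twist the identity $e_\eta e_\eta=e_{2\eta}$ by this action.

Let $O$ be an open neighbourhood of $C_i$ on which $h_i$ generates an action of $\R/\Z$ whose orbits have action $d_i$. Choose an admissible $q\in\Poi$, $q\ge0$, that vanishes exactly on $C_i$. By Sard's theorem and properness, there is an interval $[c_0,c_2]$ of regular values of $q$, with $c_0>0$ and $\{q\le c_2\}\subset O$. Let $p=\theta(q)$, where $\theta$ is smooth, vanishes on $[0,c_0]$, has positive derivative on $(c_0,\infty)$, and is affine at infinity.

Multiplying $\theta$ by a small constant, we arrange that $p\le\epsilon_0$ on $B$, and that all $1$-periodic orbits of $p$ and $2p$ are constant. Property (1) follows, since $h_i<-\epsilon_0$ on $\{h\le0\}\setminus C_i$. A critical point of $p$ either lies in $\{q\le c_0\}$ and has action $0$, or lies in $\{q>c_2\}$ and has action greater than $\theta(c_2)$.

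Fix $c_1\in(c_0,c_2)$, and let $\Sigma=\{q=c_1\}$ and $U=\{q<c_1\}$. On $\{q\le c_2\}$, the functions $p\pm h_i$ have the same time one map as $p$. Hence none of $p$, $2p$, $p\pm h_i$ has a $1$-periodic orbit meeting $\Sigma$.

For the second step, fix a compatible almost complex structure that is of contact type at infinity and invariant under the circle action on $\{q\le c_2\}$. Consider the Floer equations of these four functions on the cylinder. Consider also the two equations on the pair of pants with Hamiltonian $1$-forms
\begin{equation}\label{E:Pants}
p\,\beta_1+p\,\beta_2\qquad\text{and}\qquad(p+h_i)\beta_1+(p-h_i)\beta_2 .
\end{equation}
We will use admissible perturbations of these equations that are linear outside a fixed compact set. By the maximum principle, all solutions of finite energy stay in a fixed compact set, and we measure the size of a perturbation in $C^\infty$ there.

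We claim there is $\delta>0$ such that, for all sufficiently small perturbations, no solution of geometric energy less than $\delta$ meets $\Sigma$. Otherwise, we find a sequence of solutions meeting $\Sigma$ whose energies and perturbations tend to zero. There is no bubbling. After translating along an end if necessary, a subsequence converges to a zero energy solution of one of the unperturbed equations, passing through $\Sigma$. Its derivative takes values in the Hamiltonian vector fields of $\Poi$, so $q$ is constant on it. Its restriction to a circle in an end is then a $1$-periodic orbit in $\Sigma$, which is impossible. This proves the claim. We also require $\delta<\theta(c_2)$.

For the third step, let $\eta<\delta/2$. Choose $p'\in\Poi$ and non-degenerate Hamiltonians $H$, $H_2$ with
\[
H\prec p'\prec p,\qquad 2p'\prec H_2\prec2p,
\]
where $H>-\eta$ is very close to $p$. Choose regular data, close to the first equation in \eqref{E:Pants}, for the product
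\begin{equation}\label{E:Untwisted}
CF^\delta_{-\eta}(H)\otimes CF^\delta_{-\eta}(H)\to CF^\delta_{-2\eta}(H_2).
\end{equation}
The generators of these complexes are exactly the orbits contained in $U$. They are close to constant loops, and their actions are close to $0$.

The form $\beta_1-\beta_2$ has integer periods, so it equals $d\vartheta$ for a map $\vartheta$ from the pair of pants to $\R/\Z$. We may choose the $\beta_j$ so that $\vartheta=t$ on the first input, $\vartheta=-t$ on the second, and $\vartheta=0$ on the output. For maps $w$ with values in $\{q\le c_2\}$, the substitution
\[
w(\zeta)\longmapsto\phi_{h_i}^{\vartheta(\zeta)}(w(\zeta))
\]
transforms the first equation in \eqref{E:Pants} into the second, and preserves energy. It transforms our perturbed data into monotone data whose output is $H_2$ and whose inputs are
\[
H^\pm_t=\pm h_i+H_t\circ\phi_{h_i}^{\mp t}.
\]
Keep these data near $\overline U$. Using a cutoff, extend them to regular monotone data on $\What$ that are close to the second equation in \eqref{E:Pants}, with $H^\pm\prec p'\pm h_i$. They compute a product
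\begin{equation}\label{E:Twisted}
CF^\delta_{d_i-\eta}(H^+)\otimes CF^\delta_{-d_i-\eta}(H^-)\to CF^\delta_{-2\eta}(H_2).
\end{equation}

The orbits of $H^\pm$ in $U$ correspond to those of $H$, and have actions close to $\pm d_i$. All solutions counted in these complexes and products have energy less than $\delta$, so they do not cross $\Sigma$. Consequently, the orbits in $U$ span a direct summand of $CF^\delta_{\pm d_i-\eta}(H^\pm)$, and the substitution identifies this summand with $CF^\delta_{-\eta}(H)$. On these summands, it identifies \eqref{E:Twisted} with \eqref{E:Untwisted}. Let $x^\pm$ be the images of $e_\eta$. Then $x^+x^-=e_\eta e_\eta=e_{2\eta}$. The last assertion of the lemma follows by reduction.
\end{proof}

The last lemma is the place where characteristic $2$ is essential.

\begin{lemma}\label{L:Square}
Let $f\in\Poi$ be admissible and let $x\in HF^a_s(f)$. Then $x^2\in HF^a_{2s}(2f)$ is the reduction of a class in $HF^{2a}_{2s}(2f)$.
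\end{lemma}

\begin{proof}
Represent $x$ by a cochain, also denoted $x$, in the untruncated complex $CF(H)$ for some $H\prec f$. Thus $x$ has action at least $s$, and its differential $\partial x$ has action at least $s+a$. Choose $f'\in\Poi$ and a non-degenerate $H'$ with $H\prec f'$ and $2f'\prec H'\prec2f$. The flat form $f'(\beta_1+\beta_2)$ defines a chain level product $CF(H)\otimes CF(H)\to CF(H')$.

Exchange the two inputs along a path of pairs of pants with cylindrical ends. Along this path, use Hamiltonian forms $f'\beta$ with $\beta$ closed, and monotone homotopies on the ends. Counting solutions in this family gives a bilinear operation $\cup_1$ with
\[
\partial(y\cup_1y')+\partial y\cup_1y'+y\cup_1\partial y'=y\cdot y'+y'\cdot y .
\]
As for the product, the action of the output is at least the sum of the actions of the inputs. Set
\[
\tilde x=x\cdot x+x\cup_1\partial x .
\]
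Then, modulo $2$,
\begin{align*}
\partial\tilde x&=(\partial x\cdot x+x\cdot\partial x)+(\partial x\cup_1\partial x+x\cdot\partial x+\partial x\cdot x)\\
&=\partial x\cup_1\partial x .
\end{align*}
This has action at least $2s+2a$, so $\tilde x$ is a cocycle in $CF^{2a}_{2s}(H')$. The correction $x\cup_1\partial x$ has action at least $2s+a$. Hence $\tilde x$ reduces to $x\cdot x$ at depth $a$.
\end{proof}

\section{The algebraic case}\label{S:Algebraic}

By Hironaka's theorem, a smooth affine variety is the complement of a simple normal crossings divisor in a projective manifold. Likewise, an isolated singularity has a resolution whose exceptional set is such a divisor. In both cases $Y$ bounds a neighbourhood of the divisor. The Liouville vector field points towards the divisor in the first case, and away from it in the second. Condition (P1) allows either sign, so the two cases can be treated together.

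\begin{proof}[Proof of Theorem \ref{T:Algebraic}]
In case (a), the part of the variety inside a large ball is a Liouville filling of $Y$. In case (b), a filling exists by hypothesis. By Theorem \ref{T:Periodic}, it is enough to show that $Y$ is piecewise periodic.

Let $V$, $D$, $\lambda$, $\mu_i$, $w_i$ and $\Phi$ be as in Theorem \ref{T:McLean} below. Choose $\epsilon>0$ smaller than every $|w_i|$. We take it so small that each $\{\mu_i\le4\epsilon\}$ is a compact subset of the domain of $\mu_i$, contained in $\{\Phi>0\}\cup D$. Let $\theta$ be a smooth non-increasing function with $\theta(t)=\epsilon-t$ for $t\le2\epsilon$ and $\theta(t)=-2\epsilon$ for $t\ge3\epsilon$. The functions $g_i=\theta(\mu_i)$ extend by the constant $-2\epsilon$ to smooth, Poisson commuting functions on $V$.

We next make these functions constant near $D$. Let $\kappa:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,\epsilon/3]$ and to $0$ on $[2\epsilon/3,\infty)$. Put
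\[
\chi=\prod_{j}\kappa(g_j),\qquad h_i=\chi g_i+1-\chi .
\]
The $h_i$ are functions of $g_1,\dots,g_m$, so they Poisson commute. They all equal $-2\epsilon$ near $\Phi^{-1}(0)$. They all equal $1$ near $D$, and hence near $\Phi^{-1}(c)$ for large $c$.

The Liouville vector field is transverse to the levels of $\Phi$ on the compact set $\Phi^{-1}([0,c])$. Its flow therefore identifies this set, together with the form $\lambda$, with the region of $SY$ between two disjoint graphs over $Y$. Extend the $h_i$ by constants to the rest of $SY$. Then (P1) holds.

If some $g_j$ is positive at a point, then so is $h_j$. Hence $\max_jg_j\le0$ on $\{h\le0\}$, and $\chi=1$ near this set. Near the face $\{h=h_i=0\}$ we thus have $h_i=\epsilon-\mu_i$. Its orbits there are those of $\mu_i$, traversed backwards. They are $1$-periodic, and their action is
\[
(\epsilon-\mu_i)+(\mu_i+w_i)=\epsilon+w_i\ne0 .
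\]
This verifies (P2).
\end{proof}

\begin{theorem}[McLean]\label{T:McLean}
Let $Y$ be the boundary at infinity of a smooth affine variety, or the link of a normal isolated singularity. There exist a symplectic manifold $(V,\omega)$, closed connected symplectic submanifolds $D_1,\dots,D_m$ of codimension $2$ with union $D$, and a primitive $\lambda$ of $\omega$ on $V\setminus D$, with the following properties.
\begin{enumerate}
\item On a tubular neighbourhood of each $D_i$ there is a smooth function $\mu_i\ge0$, vanishing exactly on $D_i$, whose flow rotates the normal disks with period $1$. These functions Poisson commute on their common domains.
\item The integral of $\lambda$ over an orbit of $\mu_i$ in $V\setminus D$ is $\mu_i+w_i$, where the \textit{wrapping number} $w_i$ is a non-zero constant.
\item There is a smooth function $\Phi$ on $V\setminus D$, tending to $+\infty$ along $D$, such that $\{\Phi\ge0\}\cup D$ is compact. The Liouville vector field is transverse to $\Phi^{-1}(c)$ for all $c\ge0$, and $(\Phi^{-1}(0),\ker\lambda)$ is contactomorphic to $Y$.
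\end{enumerate}
\end{theorem}

For affine varieties, where $w_i<0$, this is proved in \cite[Section 5]{McLean12}; see also \cite[Section 2.1]{GP}. For links, where $w_i>0$, it is contained in \cite[Section 5]{McLean16}. There, Lemma 5.25 identifies the link with the contact boundary of the exceptional divisor. Corollary 5.11 shows that this contact boundary is unchanged when the divisor is deformed to one satisfying (1). The Gorenstein hypothesis of that paper serves only to define discrepancies and indices; compare \cite{McLean18}. A systematic account of the neighbourhoods in (1) is given in \cite{TMZ}.

\end{document}
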